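\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,titlesec,hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Question}{Question}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}{Example}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\CFr}{\mathrm{CFr}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\id}{\mathrm{id}}

\title{The group of contact Dehn twists of a tight $3$-manifold}
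\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the subgroup of the contact mapping class group of a closed tight contact $3$-manifold that is generated by Dehn twists on spheres, in terms of one integer for each prime summand. This proves a conjecture of Fern\'andez and Mu\~noz-Ech\'aniz. We evaluate this integer for every universally tight prime manifold, using an enlargeability argument in place of Floer homology. In particular, the twist on the neck of a universally tight connected sum has infinite order if and only if there is an aspherical summand on each side. Finally, we show that this statement becomes false if universal tightness is replaced by tightness, or even by Stein fillability.
\end{abstract}

\tableofcontents

\section{Introduction}

Unless we say otherwise, $3$-manifolds are closed, connected and oriented, contact structures are positive and co-oriented, and contactomorphisms preserve the co-orientation.

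\subsection{Main result}

A co-oriented sphere $S$ in a tight contact $3$-manifold determines a contact mapping class $\tau_S$ supported near $S$, the \emph{contact Dehn twist}. Its square is smoothly isotopic to the identity. Fern\'andez and Mu\~noz-Ech\'aniz \cite{FME} used these twists to produce the first contactomorphisms of infinite order that are \emph{exotic}, meaning formally trivial but not contact isotopic to the identity. They considered the neck $S_\#$ of a connected sum
\[
(Y_\#,\xi_\#)=(Y_-,\xi_-)\#(Y_+,\xi_+).
\]
They proved that $\tau_{S_\#}$ has infinite order if both $Y_\pm$ are irreducible and neither of the contact invariants $\mathbf c(\xi_\pm)$ lies in the image of the $U$-map on monopole Floer homology with rational coefficients. They also proved that $\tau_{S_\#}^2$ is formally trivial if the Euler classes $e(\xi_\pm)$ vanish.

The Floer-theoretic hypothesis fails on every $L$-space, on the $3$-torus, and whenever the contact invariant is zero. This leaves open

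\begin{Question}
On which tight connected sums does $\tau_{S_\#}$ have infinite order?
\end{Question}

Our main result removes irreducibility, and answers the question completely for universally tight structures.

\begin{Theorem}\label{main}
Let $(Y_\pm,\xi_\pm)$ be tight contact $3$-manifolds, possibly reducible.
\begin{enumerate}[label=(\Alph*)]
\item The twist $\tau_{S_\#}$ has infinite order in $\pi_0\Cont(Y_\#,\xi_\#)$ if each of $(Y_\pm,\xi_\pm)$ has an aspherical prime summand $(N,\xi)$ satisfying at least one of the following:
\begin{enumerate}[label=(\roman*)]
\item $\xi$ is universally tight;
\item $\mathbf c(\xi)\notin\mathrm{Im}\,U$;
\item $e(\xi)$ has infinite order.
\end{enumerate}
\item If $e(\xi_-)$ or $e(\xi_+)$ has finite order $r$, then $\tau_{S_\#}^{4r}$ is formally trivial.
\item If $\xi_\pm$ are universally tight, then $\tau_{S_\#}$ has infinite order if and only if both $Y_\pm$ have an aspherical prime summand. It is trivial if one of $Y_\pm$ is a connected sum of lens spaces and copies of $S^1\times S^2$. In all other cases it has order two.
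\end{enumerate}
\end{Theorem}

We count $S^3$ as a lens space. A prime manifold satisfying (ii) is automatically aspherical, because $U$ is onto for the other prime manifolds \cite{KM}. So (A) contains the theorem of \cite{FME}.

Theorem \ref{main} follows from a computation of the whole subgroup
\[
\Tw(Y,\xi)\subset\pi_0\Cont(Y,\xi)
\]
generated by the twists on all embedded spheres. Given a Darboux ball $B\subset(N,\xi)$, let $\tau_{\partial B}$ be the twist on a sphere just outside $B$, regarded as a mapping class relative to $B$.

\begin{Definition}
The integer $d(N,\xi)\geq0$ is the generator of the group of those $k\in\Z$ for which $\tau_{\partial B}^k$ is contact isotopic to the identity relative to $B$. Thus $d=0$ means that $\tau_{\partial B}$ has infinite order.
\end{Definition}

By \cite{Colin,DG}, a tight contact manifold has a unique decomposition
\begin{equation}\label{prime}
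(Y,\xi)=(Y_1,\xi_1)\#\cdots\#(Y_n,\xi_n)\ \#\ \#^g(S^1\times S^2,\xi_{\mathrm{st}})
\end{equation}
with each $Y_j$ irreducible and different from $S^3$.

\begin{Theorem}\label{twistgroup}
Let $(Y,\xi)$ be tight, and put $d_j=d(Y_j,\xi_j)$. Then
\[
\Tw(Y,\xi)\ \cong\ \Z^g\ \oplus\ \frac{\Z/d_1\oplus\cdots\oplus\Z/d_n}{\langle(1,\dots,1)\rangle}.
\]
The generator of $\Z/d_j$ is the twist $t_j$ on the sphere that cuts off $Y_j$. The factor $\Z^g$ is generated by the twists on the non-separating spheres of the last $g$ summands.
\end{Theorem}

\begin{Corollary}\label{gcd}
Let $(Y_\pm,\xi_\pm)$ be tight, and let $d_\pm$ be the least common multiple of the integers $d$ of its irreducible summands. Then $\tau_{S_\#}^k=1$ if and only if $k\in d_-\Z+d_+\Z$.
\end{Corollary}

The computation of $d$ is the following.

\begin{Theorem}\label{values}
Let $(N,\xi)$ be universally tight and prime. Then
\[
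d(N,\xi)=\begin{cases}
0&\text{if $N$ is aspherical,}\\
1&\text{if $N$ is a lens space or $S^1\times S^2$,}\\
2&\text{if $\pi_1N$ is finite and not cyclic.}
\end{cases}
\]
\end{Theorem}

So for universally tight $\xi$ the group $\Tw(Y,\xi)$ depends only on the manifold $Y$. We also obtain exotic subgroups of any rank.

\begin{Corollary}\label{conj}
Suppose that $m+1$ of the summands $(Y_j,\xi_j)$ in \eqref{prime} are aspherical and satisfy one of (i)--(iii). Then any $m$ of the corresponding twists $t_j$ generate a subgroup $\Z^m\subset\pi_0\Cont(Y,\xi)$. If the Euler classes of these summands are torsion, then a finite index subgroup of this $\Z^m$ is formally trivial.
\end{Corollary}

Under (ii), and with vanishing Euler classes, the existence of this $\Z^m$ is conjectured in \cite[\S1.1]{FME}. The corresponding statement is proved there for loops of contact structures.

In view of Theorem \ref{values}, one would like to prove that $d=0$ for \emph{every} tight structure on an aspherical manifold. This is false.

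\begin{Theorem}\label{counter}
For $a\geq3$, let $N_a$ be the result of $(-a)$-surgery on three circles $S^1\times\{q_i\}$ in $S^1\times S^2$. Then $N_a$ is aspherical, and it carries a Stein fillable contact structure $\xi_a$ with $e(\xi_a)=0$ such that $d(N_a,\xi_a)$ is an even divisor of $2(a-1)$. In particular, $\tau_{S_\#}^{2(a-1)}=1$ on $(N_a,\xi_a)\#(Y,\xi)$ for every tight $(Y,\xi)$.
\end{Theorem}

We do not determine $d$ for all virtually overtwisted prime manifolds. By Theorem \ref{twistgroup}, this is all that remains in order to know $\Tw(Y,\xi)$ for every tight manifold.

\subsection{Examples}

\begin{Example}
The link of a normal surface singularity is irreducible \cite{Neumann}, and its canonical contact structure is universally tight \cite{LO}. Its fundamental group is finite exactly for quotient singularities. So $d=0$ for all other singularities. This includes the rational singularities that are not quotients, whose links are $L$-spaces. Their Euler classes are torsion, so the sum of two such links has an exotic contactomorphism of infinite order.
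\end{Example}

\begin{Example}
The structures $\ker(\cos(k\theta)\,dx-\sin(k\theta)\,dy)$ on $T^3$ are universally tight and have zero Euler class. On a sum of $n$ such tori we get $\Tw\cong\Z^{n-1}$, and the squares of all twists are formally trivial. None of the summands satisfies (ii).
\end{Example}

\subsection{Context}

The contact twist on the non-separating sphere of $S^1\times S^2$ goes back to Gompf \cite{Gompf}. It has infinite order for formal reasons. The relation between $\tau_{\partial B}$ and the evaluation of contact structures at a point is due to \cite{FME}, and the obstruction (ii) is due to Mu\~noz-Ech\'aniz \cite{ME}. We use both. The treatment of connected sums in \cite{FME} rests on the $h$-principle for convex spheres of \cite{FMP}, together with the vanishing of $\pi_1\Diff(Y_\#)$ for two aspherical summands. This vanishing fails for three or more summands, and our argument uses neither ingredient.

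Two of our methods are adapted from other subjects. The proof of Theorem \ref{twistgroup} uses surgery on families of spheres, a technique of Hatcher \cite{Hatcher}. It is a contact analogue, at the level of fundamental groups, of the cutting and capping construction of Boyd, Bregman and Steinebrunner \cite{BBS1,BBS2}. The aspherical case of Theorem \ref{values} is modelled on the enlargeability obstruction of Gromov and Lawson to positive scalar curvature \cite{GL}. Theorem \ref{counter} depends on the classification of Ghiggini, Lisca and Stipsicz \cite{GLS}.

\subsection{Sketch of the proofs}

The integer $d$ measures how many times a loop of contactomorphisms with contractible orbits can rotate the contact plane. If $N$ is aspherical and $d\neq0$, such a loop yields a family $(\xi_v)_{v\in S^2}$ of contact structures whose planes at a point sweep out $S^2$ with non-zero degree. The universal cover $\widetilde N$ is large, so it admits a very slowly varying map $u:\widetilde N\to S^2$ that is constant at infinity and has Hopf invariant $\pm1$. The plane field $y\mapsto\widetilde\xi_{u(y)}(y)$ is then contact, and a version of Gray's theorem shows that it is tight. It agrees with $\widetilde\xi$ at infinity but has a different Hopf invariant. This contradicts Eliashberg's classification on the ball.

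For Theorem \ref{twistgroup} we must show that a prime summand gains no extra freedom to rotate when it moves inside a connected sum. We record its motion as a cyclic chain of submanifolds, cap each of them off with tight balls, and contract the chain by surgery.

For Theorem \ref{counter} we find a contact structure that is invariant under a circle action and is also isotopic to its conjugate. The circle action then gives two loops of contactomorphisms that are smoothly homotopic and rotate the planes in opposite directions.

\subsection{Outline}

In \S\ref{background} we fix notation and state the standard results that we use. In \S\ref{loops} we relate twists to loops of contactomorphisms. Theorem \ref{values} is proved in \S\ref{ut}. In \S\ref{moving} we study a prime summand moving in a connected sum, and in \S\ref{sums} we deduce Theorems \ref{main} and \ref{twistgroup} and their corollaries. Theorem \ref{counter} is proved in \S\ref{finite}.

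\section{Background}\label{background}

\subsection{Notation}

We write $\Cont(Y,\xi,B)$ for the group of contactomorphisms that fix a Darboux ball $B$ pointwise. We write $\mathcal C(Y,\xi)$ and $\Xi(Y,\xi)$ for the components of $\xi$ in the spaces of contact structures and of co-oriented plane fields. Evaluation at a point $p$ maps both spaces to the sphere $S^2$ of co-oriented planes in $T_pY$. The \emph{degree} of a sphere in $\mathcal C(Y,\xi)$ or $\Xi(Y,\xi)$ is the degree of its composition with this map. The conjugate $\overline\xi$ is $\xi$ with the opposite co-orientation.

Let $\CFr(Y)$ be the circle bundle of oriented lines in $\xi$, and let $\zeta\in\pi_1\CFr(Y)$ be the class of a fibre. This class is central. If $\xi$ is tight then $e(\xi)$ vanishes on embedded spheres \cite{El92}, hence on $\pi_2Y$, and so $\zeta$ has infinite order.

We use geometrisation, including the Poincar\'e conjecture, without further comment.

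\subsection{Tight balls}

We need the following results of Eliashberg \cite{El92,El93}; see also \cite{EM}.
\begin{enumerate}[label=(E\arabic*)]
\item Two tight contact structures on a ball that agree near the boundary are isotopic relative to a neighbourhood of the boundary. The tight structure on $S^3$ is unique up to isotopy.
\item A compactly supported contactomorphism of the interior of a tight ball is contact isotopic to the identity with compact support.
\end{enumerate}
By a contact embedding of a compact submanifold we always mean the germ of a contact embedding of a neighbourhood.

\begin{Lemma}\label{cap}
Let $Q$ be a compact connected codimension zero submanifold of a tight contact manifold, bounded by spheres.
\begin{enumerate}[label=(\alph*)]
\item There is a contact embedding of $Q$ into a closed tight manifold $\widehat Q$ whose complement is a union of balls.
\item Let $h$ be a contact embedding of $Q$ into a closed tight manifold $M$ that induces an isomorphism on $\pi_1$. Then $h$ extends to a contactomorphism $\widehat Q\to M$, which is unique up to contact isotopy relative to $Q$.
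\end{enumerate}
\end{Lemma}

\begin{proof}
By convex surface theory \cite{Gi91}, an outer collar of each boundary sphere contains a parallel sphere with the characteristic foliation of the boundary of a Darboux ball. Cut along these spheres and glue in Darboux balls. Suppose the result contained an overtwisted disk. A contact isotopy shrinks the Darboux balls and moves them off the disk. Its inverse moves the disk into the complement of the balls, which is tight. This proves (a).

In (b), van Kampen's theorem shows that each component of $M\setminus h(Q)$ is simply connected and has one boundary sphere. So it is a ball, and $h$ extends to a diffeomorphism. By (E1) we can correct the extension to a contactomorphism. Uniqueness is (E2).
\end{proof}

The same argument as in (a), applied in the universal cover, shows that the prime summands of a universally tight manifold are universally tight.

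\subsection{The contact Dehn twist}

We recall three facts from \cite[\S3]{FME}.
\begin{enumerate}[label=(T\arabic*)]
\item In a tight manifold, $\tau_S$ depends only on the smooth isotopy class of the co-oriented sphere $S$. It has a representative supported in any given collar of $S$.
\item The space of Darboux balls is homotopy equivalent to $\CFr(Y)$. In the resulting exact sequence
\[
\pi_1\Cont(Y,\xi)\longrightarrow\pi_1\CFr(Y)\longrightarrow\pi_0\Cont(Y,\xi,B)
\]
the class $\zeta$ maps to $\tau_{\partial B}$. In other words, $\tau_{\partial B}$ is the end of a contact isotopy, supported near $B$, that turns $B$ once about its axis.
\item The class $\tau_{\partial B}^2$ is the image of a generator under the connecting maps
\[
\pi_2S^2\to\pi_1\mathcal C(Y,\xi,B)\to\pi_0\Cont(Y,\xi,B),
\]
where $\mathcal C(Y,\xi,B)$ consists of the structures equal to $\xi$ on $B$. These maps are compatible with their formal analogues. Hence, if $\Xi(Y,\xi)$ contains a sphere of degree $m$, then $\tau_{\partial B}^{2m}$ is formally trivial relative to $B$.
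\end{enumerate}

\subsection{Counting Stein structures}

Lisca and Mati\'c \cite{LM} proved that two Stein structures on a compact $4$-manifold $X$ that induce isotopic contact structures on $\partial X$ have the same first Chern class. We use this in the following form, which is immediate.
\begin{enumerate}
\item[(S)] Suppose that $\partial X$ has exactly $T<\infty$ isotopy classes of tight structures, and that Stein structures on $X$ realise $T$ different first Chern classes. Then every tight structure on $\partial X$ is induced by a Stein structure $J$ on $X$, and its isotopy class is determined by $c_1(J)$.
\end{enumerate}
Replacing $J$ by $-J$ conjugates the contact structure and changes the sign of $c_1$.

\section{Contact Dehn twists and loops of contactomorphisms}\label{loops}

\subsection{Rotating the contact plane}

Let $(\phi_t)$ be a loop in $\Cont(N,\xi)$ based at the identity. We say that it has \emph{rotation number $k$} if the loop $d\phi_t(\ell)$ represents $\zeta^k$, for $\ell\in\CFr(N)$. Since $\zeta$ is central, the choice of $\ell$ does not matter. The orbits of such a loop are contractible in $N$. By (T2):

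\begin{Lemma}\label{rot}
There is a loop in $\Cont(N,\xi)$ with rotation number $k$ if and only if $k\in d(N,\xi)\Z$.
\end{Lemma}

The next lemma is the criterion of \cite[\S3.2]{FME}, extended to all powers of the twist.

\begin{Lemma}\label{sphere}
Let $N$ be aspherical. Then $d=d(N,\xi)$ is even, and $\mathcal C(N,\xi)$ contains a sphere of degree $\pm d/2$ based at $\xi$.
\end{Lemma}

\begin{proof}
Take a loop $(\phi_t)$ with rotation number $d$. For aspherical $N$, the evaluation map $\pi_1\Diff(N)\to\pi_1N$ is injective. This follows from the known homotopy type of $\Diff_0(N)$; see \cite{BK2} and the references in \cite[\S3.2]{FME}. So the loop bounds a disk $(\phi_v)_{v\in D^2}$ of diffeomorphisms. The structures $\xi_v=\phi_v^*\xi$ equal $\xi$ for $v\in\partial D^2$, so they form a sphere in $\mathcal C(N,\xi)$.

The map $d\phi_v$ identifies $\xi_v(p)$ with $\xi(\phi_v(p))$. Hence the Euler number of the bundle $v\mapsto\xi_v(p)$ over $D^2/\partial D^2$ is the Euler number of $\xi$ over the disk $v\mapsto\phi_v(p)$ relative to $d\phi_t(\ell)$, which is $\pm d$. This bundle is the pull-back of $TS^2$ under evaluation, so its Euler number is also twice the degree.
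\end{proof}

\begin{Proposition}\label{criteria}
Let $N$ be aspherical. If $\mathbf c(\xi)\notin\mathrm{Im}\,U$, or if $e(\xi)$ has infinite order, then $d(N,\xi)=0$.
\end{Proposition}

\begin{proof}
Let $\beta$ be a sphere of degree $m$ in $\mathcal C(N,\xi)$. By Lemma \ref{sphere} it suffices to show that $m=0$.

When $\mathbf c(\xi)\neq0$, the families invariant of \cite{ME} satisfies $U\cdot\mathbf{Fc}(\beta)=\pm m\,\mathbf c(\xi)$; see \cite[\S4.2]{FME}. The coefficients are rational, so this settles the first case.

For the second, trivialise $TN$ and regard $\beta$ as a map $N\times S^2\to S^2$. The Euler class of $TS^2$ pulls back to $e(\xi)+2mx$, where $x$ generates $H^2(S^2)$. Its square $4m\,e(\xi)x$ must vanish, so $m=0$.
\end{proof}

\subsection{Formal triviality}

\begin{Lemma}\label{formal}
If $e(\xi)$ has finite order $r$, then $\tau_{\partial B}^{4r}$ is formally trivial relative to $B$.
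\end{Lemma}

\begin{proof}
By (T3) we need a sphere of degree $2r$ in $\Xi(Y,\xi)$. Spheres based at $\xi$ are sections of a bundle over $Y$ with fibre $\Omega^2S^2$, associated to the $\mathrm{SO}(2)$-bundle $\xi$. Sections can be multiplied using the loop product, and this adds both degrees and obstruction cochains. Each component of the fibre has $\pi_1=\Z$ and $\pi_2=\Z/2$.

Choose a section of degree one over the $1$-skeleton. Its primary obstruction in $H^2(Y;\Z)$ is a characteristic class of $\xi$, hence a multiple of $e(\xi)$. So the $r$-th power of the section extends over the $2$-skeleton, after a change on the $1$-cells. The next obstruction cochain has values in $\Z/2$, so the square of this extension extends over $Y$.
\end{proof}

\subsection{Relations among twists}

\begin{Lemma}\label{pants}
Let $(Y,\xi)$ be tight, and let $Q\subset Y$ be a copy of $S^3$ with $r\geq1$ open balls removed. Co-orient its boundary spheres $S_1,\dots,S_r$ into $Q$. Then $\tau_{S_1}\cdots\tau_{S_r}=1$. In particular, reversing the co-orientation of a sphere inverts its twist.
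\end{Lemma}

\begin{proof}
Cap off $Q$ with Darboux balls $B_1,\dots,B_r$ as in Lemma \ref{cap}. By (E1) the result is the standard sphere $S^3\subset\mathbb C^2$. Consider the contact circle action $(z_1,z_2)\mapsto(z_1,e^{it}z_2)$. After a contact isotopy, the $B_i$ are small invariant balls centred on the fixed circle, and the action turns each of them once about its axis.

This loop of $r$-tuples of Darboux balls is therefore induced by a loop of contactomorphisms. Its monodromy, which is $\tau_{\partial B_1}\cdots\tau_{\partial B_r}$ by (T2), is thus trivial relative to the balls. Extend the isotopy to $Y$ by the identity and use (T1). The last assertion is the case $r=2$.
\end{proof}

\section{The boundary twist on universally tight $3$-manifolds}\label{ut}

In this section we prove Theorem \ref{values}.

\subsection{Large universal covers}

The following is a form of the enlargeability of aspherical $3$-manifolds, in the sense of \cite{GL}. We need a map to $\R^3$ rather than to $S^3$, so we include the proof.

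\begin{Lemma}\label{large}
Let $N$ be aspherical, and give $\widetilde N\cong\R^3$ a metric lifted from $N$. For every $\varepsilon>0$ there is a smooth bounded map $w:\widetilde N\to\R^3$ with $|dw|\leq\varepsilon$, such that the preimage of the closed unit ball is compact and $w$ has degree $\pm1$ over this ball.
\end{Lemma}

\begin{proof}
It suffices to find maps $w:\widetilde N\to[-2,2]^3$ with arbitrarily small Lipschitz constant that send the complement of a compact set to the boundary and have degree $\pm1$. Indeed, such a map can be smoothed, moving it by less than $1/2$ and at most doubling the Lipschitz constant. The existence of these maps is invariant under bi-Lipschitz homeomorphisms.

Suppose first that $\widetilde N$ is bi-Lipschitz to a complete simply connected manifold of non-positive curvature. There $\exp^{-1}$ is a $1$-Lipschitz homeomorphism to $\R^3$. Compose $\varepsilon\exp^{-1}$ with the nearest point projection to the cube. This covers the geometries $\mathbb H^3$, $\mathbb E^3$ and $\mathbb H^2\times\R$. It also covers all non-geometric $N$. These are Haken, and Kapovich and Leeb \cite{KL} proved that the universal cover of a closed Haken manifold that is neither Nil nor Sol is bi-Lipschitz homeomorphic to that of a closed non-positively curved manifold.

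The remaining geometries are Nil, Sol and $\widetilde{\mathrm{SL}}_2$. They are given by the metrics
\begin{gather*}
dx^2+dy^2+(dz-x\,dy)^2,\qquad dx^2+e^{2x}dy^2+e^{-2x}dz^2,\\
dx^2+e^{2x}dy^2+(dz-e^x dy)^2
\end{gather*}
on $\R^3$. In each case $|dx|=1$, and $|dy|$ and $|dz|$ are bounded by some constant $C$ on the slab $|x|\leq3/\varepsilon$. Let $\kappa:\R\to[-2,2]$ be the nearest point projection. Let $\chi:\R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. With $\delta=\varepsilon/C$, the map
\[
w=\big(\kappa(\varepsilon x),\ \chi(\varepsilon x)\kappa(\delta y),\ \chi(\varepsilon x)\kappa(\delta z)\big)
\]
is $7\varepsilon$-Lipschitz. It maps a bounded open box homeomorphically onto the open cube, and maps everything else to the boundary.
\end{proof}

\subsection{Slowly varying families}

Let $(\alpha_v)_{v\in S^2}$ be a smooth family of positive contact forms on $N$, with lifts $\widetilde\alpha_v$ to $\widetilde N$. Given a smooth map $u:\widetilde N\to S^2$, define a $1$-form on $\widetilde N$ by
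\[
\alpha^u(y)=\widetilde\alpha_{u(y)}(y).
\]

\begin{Lemma}\label{gray}
There is $\varepsilon_0>0$ such that $\alpha^u$ is a positive contact form whenever $|du|\leq\varepsilon_0$. If $(u_s)_{s\in[0,1]}$ is a smooth homotopy with $|du_s|\leq\varepsilon_0$ and with $|\partial_su_s|$ bounded, then $\ker\alpha^{u_0}$ and $\ker\alpha^{u_1}$ are contactomorphic.
\end{Lemma}

\begin{proof}
At a point $y$, the forms $d\alpha^u$ and $d\widetilde\alpha_{u(y)}$ differ by a term of norm at most a constant times $|du|$. The constant is uniform because $N\times S^2$ is compact. So there are $\varepsilon_0,c,C>0$ such that
\[
\alpha^u\wedge d\alpha^u\geq c\cdot\mathrm{vol}\quad\text{and}\quad|\alpha^u|\leq C\qquad\text{whenever }|du|\leq\varepsilon_0.
\]
In particular, the restriction of $d\alpha^u$ to $\ker\alpha^u$ has norm at least $c/C$.

Put $\beta_s=\alpha^{u_s}$. The vector field in Gray's theorem is the section $V_s$ of $\ker\beta_s$ such that $\iota_{V_s}d\beta_s=-\partial_s\beta_s$ on $\ker\beta_s$. Now $|\partial_s\beta_s|$ is at most a constant times $|\partial_su_s|$, so $V_s$ is uniformly bounded. The metric on $\widetilde N$ is complete. Hence $V_s$ integrates to diffeomorphisms of $\widetilde N$ for all $s\in[0,1]$, and these carry $\ker\beta_0$ to $\ker\beta_s$.
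\end{proof}

\begin{Proposition}\label{aspherical}
Let $N$ be aspherical and $\xi$ universally tight. Then every sphere in $\mathcal C(N,\xi)$ has degree zero, and so $d(N,\xi)=0$.
\end{Proposition}

\begin{proof}
Let $\xi_v=\ker\alpha_v$ be a sphere of degree $m$. We may assume that it is smooth and that $\xi_*=\xi$ at the base point $*\in S^2$. Fix a smooth map $h:\R^3\to S^2$ of Hopf invariant one that equals $*$ outside the unit ball. Take $w$ as in Lemma \ref{large}, with $\varepsilon\cdot\sup|dh|\leq\varepsilon_0$, and put
\[
u_s=h(sw),\qquad u=u_1,\qquad \xi'=\ker\alpha^{u}.
\]
We have $|du_s|\leq\varepsilon_0$, and $|\partial_su_s|$ is bounded because $w$ is bounded. The map $u_0$ is constant. By Lemma \ref{gray}, $\xi'$ is contactomorphic to the lift of $\xi_{h(0)}$. Since $\xi_{h(0)}$ is isotopic to $\xi$, it follows that $\xi'$ is tight.

Outside a compact set we have $u=*$, and so $\xi'=\widetilde\xi$ there. Enclose this set in the interior of a ball. By (E1), $\xi'$ and $\widetilde\xi$ are homotopic as plane fields through a compactly supported homotopy.

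On the other hand, trivialise $T\widetilde N$ so that $\widetilde\xi$ is the constant plane field $*$. The lifted family becomes a map $G:\widetilde N\times S^2\to S^2$ with $G(y,*)=*$, and $G(y,\cdot)$ has degree $\pm m$. The plane field $\xi'$ is the map $y\mapsto G(y,u(y))$. Let $c_s$ be a contraction of $\widetilde N$ to a point $y_0$. Then $G(c_s(y),u(y))$ is a compactly supported homotopy from this map to $G(y_0,\cdot)\circ u$. The Hopf invariant of $u$ is $\pm1$, so that of $\xi'$ is $\pm m^2$. That of $\widetilde\xi$ is zero. Therefore $m=0$, and Lemma \ref{sphere} gives $d=0$.
\end{proof}

\subsection{Spherical manifolds}

If a finite group $\Gamma\subset\mathrm U(2)$ acts freely on $S^3$, then $S^3/\Gamma$ inherits a \emph{standard} contact structure. The next lemma is probably known to experts. Its first step follows Gadgil \cite{Gadgil}, and its second uses a comparison of the kind made for lens spaces by Fossati \cite{Fossati}.

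\begin{Lemma}\label{standard}
Up to conjugation, every universally tight $(N,\xi)$ with finite fundamental group is contactomorphic to a standard quotient $S^3/\Gamma$.
\end{Lemma}

\begin{proof}
For lens spaces this is part of the classification of Giroux and Honda \cite{Gi00,Honda}. Otherwise $N=\pm S^3/\Gamma$ as an oriented manifold, with $\Gamma\subset\mathrm U(2)$ non-abelian.

We first exclude the minus sign. We claim that there is a cyclic subgroup $C\subset\Gamma\cap\mathrm{SU}(2)$ of order $p\geq3$ on which $e(\xi)\in H^2(N)=\mathrm{Hom}(\Gamma,S^1)$ vanishes. If $[\Gamma,\Gamma]$ has more than two elements, take $C\subset[\Gamma,\Gamma]$. If not, the classification of the groups $\Gamma$ shows that $\Gamma$ contains the quaternion group $Q_8\subset\mathrm{SU}(2)$. The class $e(\xi)$ is divisible by two, so it vanishes on $Q_8$, and we take $C\subset Q_8$ of order four. With the minus sign, $\xi$ would lift to a universally tight structure with zero Euler class on $-S^3/C=L(p,1)$. But the standard structure on $L(p,1)$ has Euler class $\pm2\neq0$ in $\Z/p$.

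So $N=S^3/\Gamma$ bounds the minimal resolution $X$ of $\mathbb C^2/\Gamma$. This is a negative definite plumbing of spheres along a star-shaped tree with three arms and weights $-b_v\leq-2$. The manifold $N$ has exactly $\prod_v(b_v-1)$ tight structures, by Wu \cite{Wu} if the central weight is at most $-3$, and by Ghiggini \cite{Ghiggini} if it is $-2$, since $N$ is an $L$-space. Legendrian surgery gives Stein structures on $X$ whose first Chern classes are all the vectors $r=(r_v)$ with $|r_v|\leq k_v:=b_v-2$ and $r_v\equiv k_v\pmod2$. So (S) applies, and the tight structures are indexed by these vectors.

Consider Gompf's invariant $\Theta=c_1^2-2\chi-3\sigma$, computed on any almost complex filling \cite{Gompf}. The difference of its values on two plane fields is multiplicative under finite covers: by Chern--Weil theory it is the integral over $[0,1]\times N$ of the first Pontryagin form of a connection that restricts at each end to the flat connection on the corresponding plane field. By (E1), all universally tight structures on $N$ therefore have the same $\Theta$. For the standard structure we may compute with the resolution, where $c_1=-k$. Hence the vector $r$ of a universally tight structure satisfies
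\[
\sum_{v,v'}A_{vv'}r_vr_{v'}=\sum_{v,v'}A_{vv'}k_vk_{v'},
\]
where $A$ is minus the inverse of the intersection matrix. All entries of $A$ are positive, so $r=\pm k$. Thus $N$ has only one universally tight structure up to isotopy and conjugation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{values}]
The aspherical case is Proposition \ref{aspherical}. In the other cases we may assume that $\xi$ is standard, by Lemma \ref{standard} and the uniqueness of the tight structure on $S^1\times S^2$ \cite{El92}. Conjugation does not change $d$.

On a lens space, the action $(z_1,z_2)\mapsto(z_1,e^{it}z_2)$ has rotation number $\pm1$, as one sees at a fixed point. So does the rotation of $S^1\times S^2$ about the axis of $S^2$. Hence $d=1$ in these cases.

Let $\Gamma$ be non-cyclic. The centre of $\mathrm U(2)$ gives a loop with rotation number $\pm2$, as observed in \cite[\S3.5]{FME}. So $d$ divides $2$. Conversely, take a loop with rotation number $k$. It lifts to a loop in $\Diff(S^3)$. By the generalised Smale conjecture \cite{BK1}, the lift is homotopic to a loop in the identity component of the centraliser of $\Gamma$ in $\mathrm{SO}(4)$. The image of $\Gamma$ in $\mathrm{PU}(2)=\mathrm{SO}(3)$ is non-cyclic and so has finite centraliser. Hence this identity component lies in one of the two $\mathrm{SU}(2)$ factors of $\mathrm{SO}(4)$, and the lifted loop is contractible. Since $\zeta$ maps to the generator of the fundamental group $\Z/2$ of the frame bundle of $S^3$, the number $k$ is even. Thus $d=2$.
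\end{proof}

\section{Moving a prime summand in a tight contact $3$-manifold}\label{moving}

Throughout this section $(Y,\xi)$ is tight, and $P\subset Y$ is contactomorphic to the complement of an open Darboux ball in an irreducible contact manifold $(N,\xi_N)$ with $N\neq S^3$. Our goal is

\begin{Proposition}\label{key}
Let $(f_t)_{t\in[0,1]}$ be a contact isotopy of $Y$ with $f_0=\id$ and $f_1=\id$ near $P$. Suppose that the loop $df_t(\ell)$, for $\ell\in\CFr(P)$, represents $\zeta^k\in\pi_1\CFr(Y)$. Then $k\in d(N,\xi_N)\Z$.
\end{Proposition}

\subsection{Pieces}

Let $H=\pi_1P\subset\pi_1Y$. This group is non-trivial, is not infinite cyclic, and is not a non-trivial free product.

Let $\Sigma\subset Y$ be a finite union of disjoint spheres. Then $\pi_1Y$ acts with trivial edge stabilisers on the tree dual to the preimage $\widetilde\Sigma\subset\widetilde Y$. So $H$ fixes exactly one vertex. That is, \emph{exactly one component of $\widetilde Y\setminus\widetilde\Sigma$ is $H$-invariant}.

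\begin{Definition}
A \emph{piece} is a compact connected codimension zero submanifold $Q\subset Y$, bounded by a non-empty union of spheres, such that the image of $\pi_1Q$ in $\pi_1Y$ is conjugate to $H$. Two pieces are \emph{adjacent} if their boundaries are disjoint.
\end{Definition}

We impose no condition on the characteristic foliation of $\partial Q$. The preimage of a piece $Q$ has a unique component $\widetilde Q$ with stabiliser $H$, and $\widetilde Q$ is simply connected. If $Q'\subset Q$ are pieces, then $\widetilde Q'\subset\widetilde Q$, and $\pi_1Q'\to\pi_1Q$ is an isomorphism.

Given pairwise adjacent pieces $Q_1,\dots,Q_r$, apply the observation above to the union of their boundaries. The $H$-invariant component lies in each $\widetilde Q_i$, so its stabiliser is exactly $H$. Its closure projects to a piece $Q_1\wedge\dots\wedge Q_r$, which is contained in every $Q_i$.

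\subsection{Transport between pieces}

Let $\mathcal G$ be the following groupoid. An object is a closed tight contact manifold $M$ together with a universal cover of $\CFr(M)$. A morphism is an isotopy class of pairs consisting of a contactomorphism and a lift of it to these covers. By Lemma \ref{rot},
\begin{equation}\label{trivial}
\text{the automorphism $(\id_M,\zeta^k)$ is the identity in $\mathcal G$ if and only if $k\in d(M)\Z$.}
\end{equation}

Fix a universal cover $E\to\CFr(Y)$. Since $\zeta$ has infinite order, $E$ is a bundle over $\widetilde Y$ with fibre $\R$. For a piece $Q$, its restriction $E_Q$ to $\widetilde Q$ is therefore a universal cover of $\CFr(Q)$. Choose a capping $\widehat Q$ as in Lemma \ref{cap}. The map $\pi_1\CFr(Q)\to\pi_1\CFr(\widehat Q)$ is an isomorphism, so $E_Q$ extends to a universal cover of $\CFr(\widehat Q)$. This makes $\widehat Q$ an object of $\mathcal G$.

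Let $h:Q'\to Q$ be a contact embedding of pieces that induces an isomorphism on $\pi_1$, and let $\widetilde h:E_{Q'}\to E_Q$ be a lift. By Lemma \ref{cap}(b), the pair determines a morphism
\[
[h,\widetilde h]:\widehat Q'\to\widehat Q.
\]
The uniqueness in that lemma shows that this construction respects composition. By the contact isotopy extension theorem, the morphism depends only on the isotopy class of $(h,\widetilde h)$.

In particular, an inclusion of pieces induces a morphism, using the inclusion $E_{Q'}\subset E_Q$ as the lift. For adjacent pieces $Q$ and $Q'$, define the \emph{transport} $\widehat Q\to\widehat Q'$ by inverting the first arrow in
\[
\widehat Q\longleftarrow\widehat{Q\wedge Q'}\longrightarrow\widehat Q'.
\]
If $Q,Q',Q''$ are pairwise adjacent, then all three transports can be computed through $Q\wedge Q'\wedge Q''$. So the triangle that they form commutes.

\begin{Lemma}\label{holonomy}
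Let $Q_0,Q_1,\dots,Q_m=Q_0$ be a cyclic chain of pieces, each adjacent to the next. Then the composite of the transports is the identity.
\end{Lemma}

\begin{proof}
Move $P$ by a small smooth isotopy to a piece $P'$ whose boundary sphere $S$ is transverse to every $\partial Q_i$. We use induction on the sum over $i$ of the number of circles in $S\cap\partial Q_i$. If there are none, then $P'$ is adjacent to every $Q_i$, and the claim follows from the commuting triangles $(P',Q_i,Q_{i+1})$.

Otherwise, consider all disks in $S$ that are bounded by one of these circles. Choose such a disk $D$ that is minimal under inclusion, say with $\partial D\subset\partial Q_i$. The other circles of $S\cap\partial Q_i$, and all circles of $S\cap\partial Q_{i\pm1}$, are disjoint from $\partial D$. By minimality they are disjoint from $D$. Let $\nu$ be a thin regular neighbourhood of $\partial Q_i\cup D$, and define a piece $Q_i^*$ as follows.
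\begin{itemize}
\item If the interior of $D$ lies outside $Q_i$, put $Q_i^*=Q_i\cup\nu$. This attaches a $2$-handle along a null-homotopic curve, so it does not change $\pi_1$.
\item If $D\subset Q_i$, then $D$ gives a splitting of $H$ over the trivial group. So $D$ separates $Q_i$, and one side is simply connected. Let $Q_i^*$ be the component of the closure of $Q_i\setminus\nu$ on the other side.
\end{itemize}
In both cases $\partial Q_i^*$ is a union of spheres in $\partial\nu$. Hence $Q_i^*$ is adjacent to $Q_{i-1}$, $Q_i$ and $Q_{i+1}$. Moreover, $S\cap\partial Q_i^*$ consists of parallel copies of some of the circles of $S\cap\partial Q_i$ other than $\partial D$, each occurring at most once.

Replace $Q_i$ by $Q_i^*$. The number of circles drops. By the commuting triangles $(Q_{i\pm1},Q_i,Q_i^*)$, the composite transport is unchanged up to conjugation. This completes the induction.
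\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $P^-$ be obtained from $P$ by removing a collar of its boundary. Choose $0=t_0<\dots<t_m=1$ so that $f_t(P^-)$ lies in the interior of $f_{t_i}(P)$ for all $t\in[t_i,t_{i+1}]$. Put $Q_i=f_{t_i}(P)$ and $Q_i^-=f_{t_i}(P^-)$. We obtain a cyclic chain of adjacent pieces
\[
P^-=Q_0^-\subset Q_0\supset Q_1^-\subset Q_1\supset\dots\supset Q_m^-=P^-.
\]
Lift the isotopy to $\widetilde f_t:E\to E$, starting at the identity. Each $\widetilde f_t$ commutes with the deck transformations, so it maps $E_{P^-}$ onto $E_{f_t(P^-)}$. We obtain morphisms
\[
g_i=[f_{t_i},\widetilde f_{t_i}]:\widehat{P^-}\to\widehat{Q_i^-}.
\]
As embeddings of $P^-$ into $Q_i$, the maps $f_{t_i}$ and $f_{t_{i+1}}$ are isotopic, together with their lifts. So the transport from $Q_i^-$ through $Q_i$ to $Q_{i+1}^-$ is $g_{i+1}g_i^{-1}$. The composite around the chain is therefore $g_mg_0^{-1}=(\id,\zeta^k)$, and it is the identity by Lemma \ref{holonomy}. Since $\widehat{P^-}$ is contactomorphic to $N$, the result follows from \eqref{trivial}. \qed

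\section{Dehn twists on sums of contact $3$-manifolds}\label{sums}

\subsection{Proof of Theorem \ref{twistgroup}}

Realise \eqref{prime} by disjoint submanifolds $P_j\subset Y$, each the complement of an open Darboux ball $B_j\subset Y_j$, and by disjoint non-separating spheres $S_1,\dots,S_g$ outside them. Cutting along
\[
\Sigma=\partial P_1\cup\dots\cup\partial P_n\cup S_1\cup\dots\cup S_g
\]
leaves the $P_j$ and one further region, the \emph{central region}, which is a punctured $S^3$. Put $t_j=\tau_{\partial B_j}$ and $s_i=\tau_{S_i}$. These classes have representatives supported in disjoint thin necks, so they commute.

\emph{Generators.} Let $S$ be any sphere, transverse to $\Sigma$. If it meets $\Sigma$, choose a disk $D\subset\Sigma$ bounded by an innermost circle of intersection. A regular neighbourhood of $S\cup D$ is a three times punctured $S^3$. Its boundary consists of a copy of $S$ and two spheres that each meet $\Sigma$ in fewer circles. By Lemma \ref{pants} and induction, $\Tw(Y,\xi)$ is generated by twists on spheres disjoint from $\Sigma$.

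Since the $Y_j$ are irreducible, such a sphere bounds a punctured $S^3$ whose other boundary spheres, if any, are parallel to components of $\Sigma$. By Lemma \ref{pants} again, the $t_j$ and $s_i$ generate.

\emph{Relations.} We have $t_j^{d_j}=1$, by extending an isotopy of $Y_j$ relative to $B_j$ by the identity. Each $S_i$ occurs twice in the boundary of the central region, with opposite co-orientations. So Lemma \ref{pants} gives $t_1\cdots t_n=1$.

\emph{There are no other relations.} If $n+g\leq1$, then either the asserted group is trivial, or $Y=S^1\times S^2$ and $s_1$ has infinite order \cite{Gompf}. So assume $n+g\geq2$. Then $\pi_1Y$ is a non-trivial free product and has trivial centre. Suppose that
\[
f=\prod_jt_j^{a_j}\prod_is_i^{b_i}
\]
is the end of a contact isotopy $(f_t)$ starting at the identity. Let $W$ be the complement of the closed necks, so that $f=\id$ on $W$.

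For $p\in W$, the map $f$ acts trivially on $\pi_1(Y,p)$, because the necks are simply connected. It also acts as conjugation by the loop $f_t(p)$. So this loop is central, and hence null-homotopic. For $\ell\in\CFr(Y)$ over $p$, the loop $df_t(\ell)$ therefore represents $\zeta^{\mu(p)}$ for a unique integer $\mu(p)$. The function $\mu:W\to\Z$ is locally constant.

We compute the jump of $\mu$ across a neck on which $f$ is the $a$-th power of the twist. Let $\ell(s)$ be a path in $\CFr(Y)$ that crosses the neck. The square $df_t(\ell(s))$ shows that the jump is the class of the loop formed by $\ell(s)$ and $df(\ell(s))$. This loop lies over the neck, where the fundamental group of $\CFr$ is generated by $\zeta$. So the jump depends only on the local model. By (T2) it equals $\epsilon a$ when we cross in the direction of the co-orientation, for a universal sign $\epsilon$.

Let $c$ be the value of $\mu$ on the central region. Both sides of $S_i$ lie in this region, so $b_i=0$. On $P_j$, shrunk slightly so as to avoid the neck, we have $\mu=c+\epsilon a_j$. Proposition \ref{key} gives $c+\epsilon a_j\in d_j\Z$ for every $j$. Thus $(a_1,\dots,a_n)$ equals $-\epsilon c\,(1,\dots,1)$ in $\bigoplus_j\Z/d_j$, as required. \qed

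\subsection{Proof of Corollaries \ref{gcd} and \ref{conj}}

For Corollary \ref{gcd}, decompose $Y_-$ and $Y_+$ separately, so that $S_\#$ lies in the central region. By Lemma \ref{pants},
\[
\tau_{S_\#}^{\pm1}=\prod_{j\in I}t_j,
\]
where $I$ indexes the irreducible summands of $Y_-$. By Theorem \ref{twistgroup}, the $k$-th power of this class is trivial if and only if there is an integer $c$ with $c-k\in d_j\Z$ for $j\in I$ and $c\in d_j\Z$ for $j\notin I$. This says that $k\in d_-\Z+d_+\Z$.

In Corollary \ref{conj}, the $m+1$ summands have $d_j=0$ by Propositions \ref{criteria} and \ref{aspherical}. Suppose that a combination of $m$ of their twists equals $c\,(1,\dots,1)$. The coordinate of the remaining summand gives $c=0$, and then all the coefficients vanish. The assertion on formal triviality follows from Lemma \ref{formal}, applied to each summand. \qed

\subsection{Proof of Theorem \ref{main}}

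In (A), Propositions \ref{criteria} and \ref{aspherical} give $d_-=d_+=0$, and Corollary \ref{gcd} applies. For (B), apply Lemma \ref{formal} to the side with torsion Euler class, and extend the formal isotopy by the identity.

In (C), all prime summands are universally tight. By Theorem \ref{values}, $d_\pm=0$ if $Y_\pm$ has an aspherical summand, $d_\pm=1$ if $Y_\pm$ is a sum of lens spaces and copies of $S^1\times S^2$, and $d_\pm=2$ otherwise. Now apply Corollary \ref{gcd}. \qed

\section{Twists of finite order on Stein fillable $3$-manifolds}\label{finite}

In this section we prove Theorem \ref{counter}. Fix $a\geq3$. The manifold $N_a$ is Seifert fibred over a sphere with three cone points of order $a$. This orbifold has Euler characteristic $3/a-1\leq0$, so $N_a$ is aspherical. The group $H_1(N_a)$ has order $3a^2$, so $H^1(N_a;\Z)=0$. We have $N_a=\partial X$, where $X$ is $S^1\times B^3$ with three $2$-handles attached along the circles $S^1\times\{q_i\}$ with framing $-a$.

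\subsection{An invariant contact structure}

Give $S^1\times S^2$ the tight structure
\[
\xi_0=\ker\big(z\,d\theta+\tfrac12(x\,dy-y\,dx)\big).
\]
It is invariant under the circle action $R_t$ that translates $\theta$. The coordinates $(x_1,x_2)=(x,y)/\sqrt z$ identify the part over the open northern hemisphere with
\[
\big(S^1\times\R^2,\ \ker(d\theta+\rho\,d\varphi)\big),
\]
where $\rho=\frac12(x_1^2+x_2^2)$ and $\varphi$ is the polar angle. Translations of $\R^2$ lift to contact isotopies of this region that commute with $R_t$. Using them, choose three disjoint translates $V_1,V_2,V_3$ of the solid torus $\{\rho\leq1\}$, each with the translated coordinates.

The characteristic foliation of the torus $\{\rho=c\}$ is spanned by $\partial_\theta-c^{-1}\partial_\varphi$. In each $V_i$, remove $\{\rho<1/a\}$ and collapse the leaves of the torus $\{\rho=1/a\}$. This is a contact cut \cite{Lerman}, and smoothly it is $(-a)$-surgery. We obtain a contact structure $\xi_a$ on $N_a$, and the action $R_t$ descends to a loop in $\Cont(N_a,\xi_a)$.

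\begin{Lemma}\label{stein}
The structure $\xi_a$ is induced by a Stein structure $J$ on $X$ with $c_1(J)=0$. It has a trivialisation with respect to which $dR_t$ makes $\pm(a-1)$ full turns along an orbit.
\end{Lemma}

\begin{proof}
Let $L_i\subset V_i$ be a leaf of the torus $\{\rho=1/(a-1)\}$, oriented by $\theta$. It is a Legendrian knot, smoothly isotopic to the core, with contact framing $1-a$. Perturb this torus to a convex torus $T_i$ with two dividing curves and with $L_i$ as a Legendrian divide.

A solid torus whose convex boundary has two longitudinal dividing curves carries a unique tight structure \cite{Honda}. So in $S^1\times S^2$ the torus $T_i$ bounds a standard neighbourhood of a knot that is Legendrian isotopic to $L_i$. In $N_a$ it bounds a solid torus with meridian of slope $-a$. This solid torus is tight, since $\{1/a\leq\rho\leq1\}$ becomes a standard neighbourhood of a transverse knot after the cut. By the same uniqueness, $(N_a,\xi_a)$ is the result of Legendrian surgery on $L_1\cup L_2\cup L_3$. It therefore bounds a Stein structure $J$ on $X$ \cite{El90,Gompf}.

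Since $L_1$ generates $H_1(S^1\times S^2)$, there is a trivialisation $\sigma$ of $\xi_0$ in which $L_1$ has rotation number zero. The $L_i$ are Legendrian isotopic to each other, so all three have rotation number zero. Hence the trivialisation of $\det T(S^1\times B^3)$ defined by $\sigma$ extends over the $2$-handles \cite{Gompf}. Thus $c_1(J)=0$, and $\xi_a$ has a trivialisation that equals $\sigma$ outside the $V_i$.

Over the northern hemisphere, let $\sigma_0$ be the section of $\xi_0$ that projects to $\partial_{x_1}$. It is $R_t$-invariant. The projection of $L_1$ to $\R^2$ runs $1-a$ times around a circle, so $L_1$ has rotation number $1-a$ with respect to $\sigma_0$. Hence $\sigma$ and $\sigma_0$ differ by $\pm(a-1)$ turns along the $S^1$ factor. Along an orbit in the northern hemisphere outside the $V_i$, the map $dR_t$ preserves $\sigma_0$, so it makes $\pm(a-1)$ turns with respect to $\sigma$.
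\end{proof}

\begin{Lemma}\label{conjugate}
The structure $\xi_a$ is isotopic to $\overline{\xi_a}$.
\end{Lemma}

\begin{proof}
In the notation of \cite{GLS} we have $N_a=M(\frac1a,\frac1a,\frac1a)$. By \cite[Theorem 1.1]{GLS}, it carries exactly $a^3-(a-1)^3$ tight structures up to isotopy.

As in that paper, take three circles $S^1\times\{q_i\}$ with $q_i$ on the equator. They are Legendrian with contact framing zero. Stabilise each of them $a-1$ times, using $p_i\in\{0,\dots,a-1\}$ positive stabilisations on the $i$-th circle. This gives a Stein structure on $X$. The group $H_2(X)$ is generated by the differences of the $2$-handles, on which $c_1$ takes the values $2(p_i-p_j)$. So the number of first Chern classes obtained is the number of triples $(p_1,p_2,p_3)$ with $\min_i p_i=0$, which is $a^3-(a-1)^3$.

Thus (S) applies. Since $c_1(J)=0=c_1(-J)$, the structures $\xi_a$ and $\overline{\xi_a}$ are isotopic.
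\end{proof}

\subsection{Proof of Theorem \ref{counter}}

Use the trivialisation $\sigma$ from Lemma \ref{stein} to write
\[
\pi_1\CFr(N_a)=\pi_1N_a\times\Z,
\]
with $\zeta$ generating the second factor. The loop $R_t$ evaluates to $(\gamma,\mu)$, where $\gamma$ is the central class of a regular fibre and $\mu=\pm(a-1)$.

By Lemma \ref{conjugate} there is a diffeomorphism $\psi$, isotopic to the identity, with $\psi_*\xi_a=\overline{\xi_a}$. Then $R'_t=\psi^{-1}R_t\psi$ is a second loop in $\Cont(N_a,\xi_a)$. It is homotopic to $R_t$ in $\Diff(N_a)$, so its orbits also represent $\gamma$. The map $d\psi$ reverses the orientation of the contact planes, so $dR'_t$ makes $-\mu$ turns with respect to $\psi^*\sigma$. Since $H^1(N_a;\Z)=0$, the sections $\psi^*\sigma$ and $\sigma$ are homotopic. Hence $R'_t$ evaluates to $(\gamma,-\mu)$.

The loop $R_t(R'_t)^{-1}$ therefore has rotation number $2\mu$. By Lemma \ref{rot}, $d(N_a,\xi_a)$ divides $2(a-1)$, and by Lemma \ref{sphere} it is even. The statement about connected sums follows by extending an isotopy relative to $B$ by the identity. \qed

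\begin{Remark}
By Theorem \ref{values}, $\xi_a$ is not universally tight. By Corollary \ref{gcd}, the twist on the neck of $(N_3,\xi_3)\#(N_4,\xi_4)$ has order exactly two, although both summands are aspherical and Stein fillable and have zero Euler class.
\end{Remark}

The construction depends on a circle action, and we do not know whether this is essential.

\begin{Question}
Is $d(N,\xi)=0$ for every tight contact structure on a hyperbolic $3$-manifold? Is $d(N_a,\xi_a)$ equal to $2(a-1)$?
\end{Question}

\end{document}
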